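# Locally uniformly rotund renormings from Fréchet smooth norms and from covers of $K^2\setminus\Delta$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every Banach space with a Fréchet differentiable norm admits an equivalent locally uniformly rotund (LUR) norm. By the same method, $C(K)$ admits an equivalent pointwise lower semicontinuous LUR norm whenever the complement of the diagonal in $K^2$ has a $\sigma$-isolated cover by relatively compact sets. We verify this condition for descriptive compacta, separable Rosenthal compacta, and Fedorchuk compacta of countable spectral height. This answers questions of Haydon and of Manev, and proves a conjecture of Haydon, Moltó and Orihuela. In particular, the dual of every separable Banach space not containing $\ell_1$ is LUR renormable.

## 1. Introduction

Banach spaces are real and compact spaces are Hausdorff. A norm is *locally uniformly rotund* (LUR) if $\|x_n\|=\|x\|=1$ and $\|x+x_n\|\to2$ imply $\|x-x_n\|\to0$. We write $\tau_p$ for the pointwise topology of $C(K)$ and lsc for lower semicontinuous.

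### Four problems and what was known

**Smooth norms.** It is an old problem whether every Banach space with a Fréchet differentiable norm is LUR renormable; see [18, Chapter 6] and [1]. Haydon [7] proved this under the stronger assumption that the dual norm is LUR. The answer is also positive if the dual norm is Gâteaux differentiable [18], and for the spaces $C_0(T)$ with $T$ a tree [6].

**Descriptive compacta.** A family of subsets of a topological space is *isolated* if each member lies in an open set that misses all the other members. A compact space is *descriptive* if it has a network that is a countable union of isolated families. Haydon [7] showed that $C(K)$ is LUR renormable if $K$ is descriptive and is a continuous image of a Radon–Nikodým compactum. He asked whether descriptiveness suffices, and whether every space with a weak\* LUR dual norm is LUR renormable.

**Rosenthal compacta.** These are the spaces homeomorphic to pointwise compact sets of Baire-one functions on a Polish space. Haydon, Moltó and Orihuela [9] conjectured that $C(K)$ is LUR renormable for every separable Rosenthal compactum $K$. They noted that this would settle the problem for duals of separable spaces not containing $\ell_1$. They proved the conjecture when each function in $K$ has only countably many discontinuities; see also [15] and the announcement [16]. An example of Todorcevic [24] shows that separability cannot be dropped.

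**Fedorchuk compacta.** A continuous surjection $\pi$ between compacta is *fully closed* if $\pi(F_1)\cap\pi(F_2)$ is finite whenever $F_1,F_2$ are disjoint closed sets. A *Fedorchuk compactum* is the limit of a continuous well-ordered inverse system that starts with a point and whose neighbouring bonding maps are fully closed with metrizable fibres. Its *spectral height* is the least length of such a system.

LUR renormability of $C(K)$ was proved for height $3$ by Gul'ko, Ivanov, Shulikina and Troyanski [5]. Manev [13] proved it for finite height and asked about countable height. He later treated countable height under the extra assumption that *all* bonding maps are fully closed [14].

### Results

We solve all four problems affirmatively.

**Theorem A.** *Every Banach space whose norm is Fréchet differentiable at every nonzero point admits an equivalent LUR norm.*

Neither a Gâteaux smooth norm nor a $C^\infty$ bump function would suffice, by Haydon's examples [6].

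Let $\Delta$ denote the diagonal of $K^2$. A subset of $K^2\setminus\Delta$ is relatively compact in that space exactly when its closure in $K^2$ misses $\Delta$.

**Definition.** A compact space $K$ belongs to the class $\mathcal W$ if $K^2\setminus\Delta$ is covered by countably many isolated families of relatively compact subsets of $K^2\setminus\Delta$.

The class $\mathcal W$ is stable under taking closed subspaces. It contains the metrizable compacta, since for these $K^2\setminus\Delta$ is $\sigma$-compact.

**Theorem B.** *If $K\in\mathcal W$, then $C(K)$ admits an equivalent $\tau_p$-lsc LUR norm.*

**Theorem C.** *The following compacta belong to $\mathcal W$, and so satisfy the conclusion of Theorem B:*

1. *descriptive compacta;*
2. *separable Rosenthal compacta;*
3. *the last term $K_\gamma$ of a continuous inverse system $(K_\alpha,\pi^\beta_\alpha)_{\alpha\le\beta\le\gamma}$, where $\gamma$ is countable, $K_0$ is a point, and each $\pi^{\alpha+1}_\alpha$ is fully closed with all its fibres in $\mathcal W$.*

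Part 3 covers every Fedorchuk compactum of countable spectral height: append the limit to the system if necessary. Countability is needed, as the lexicographic cube $[0,1]^{\omega_1}$ shows [8]. Manev [13] also asks about systems whose fibres are only assumed to have LUR renormable function spaces. We do not settle that more general question.

**Corollary D.**

1. *If $X^*$ has an equivalent weak\* LUR dual norm, then $X$ is LUR renormable.*
2. *A separable Banach space $X$ contains no isomorphic copy of $\ell_1$ if and only if every quotient of $X^*$, including $X^*$ itself, is LUR renormable.*

### Method

We work with the $\sigma$-slicely constant maps of Moltó, Orihuela, Troyanski and Valdivia [18]. Such maps can be applied adaptively: the value of one may determine which is applied next. We start with maps that give only crude information about a vector $x$, and close them under countably many adaptive operations. We then show that the resulting information suffices to approximate $x$ in norm. This last step uses Ekeland's principle in Theorem A and compactness in $K^2\setminus\Delta$ in Theorem B.

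## 2. $\sigma$-slicely constant maps

Fix a Banach space $X$ and a norming linear subspace $F\subset X^*$. A *half-space* is a set $\{x:f(x)>a\}$ with $f\in F$ and $a\in\mathbb R$. We use the following theorem of Moltó, Orihuela and Troyanski [17], in the form due to Raja [20]; see also [18].

**Theorem 2.1.** *Suppose that for every $\varepsilon>0$ we can write $X=\bigcup_nX_n$ so that each $x\in X_n$ lies in a half-space $H$ with $\operatorname{diam}(H\cap X_n)<\varepsilon$. Then $X$ admits an equivalent $\sigma(X,F)$-lsc LUR norm.*

We also use a consequence of Stone's theorem [4, §4.4]: every metric space has a base $\bigcup_n\mathcal B_n$ in which each $\mathcal B_n$ is a disjoint family of nonempty open sets. We call this a *$\sigma$-disjoint base*.

A map $\Phi$ with values in an arbitrary set is *slicely constant* on $A\subset X$ if each $x\in A$ lies in a half-space $H$ such that $\Phi$ is constant on $A\cap H$. It is *$\sigma$-slicely constant* on $A$ if $A$ is a countable union of sets on each of which $\Phi$ is slicely constant.

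Both properties pass to subsets. They are preserved by translating the variable and by applying an arbitrary map to the values.

The next lemma is a parametrized form of the joint continuity lemma of [18, Chapter 4]. It plays the role that Deville's lemma plays in the recursive constructions of [7, 9, 10].

**Lemma 2.2.** *Let $\Phi:X\to I$ be $\sigma$-slicely constant. For each $i\in I$, let $\Psi_i$ be a $\sigma$-slicely constant map on $X$. Then*
$$\Theta(x)=\big(\Phi(x),\Psi_{\Phi(x)}(x)\big)$$
*is $\sigma$-slicely constant on $X$.*

*Proof.* Write $X=\bigcup_mX_m$, where each $X_m$ is bounded and $\Phi$ is slicely constant on it. For each $i$, write $X=\bigcup_nX_{i,n}$ with $\Psi_i$ slicely constant on each $X_{i,n}$. The countably many sets
$$A=\{x\in X_m:x\in X_{\Phi(x),n}\}$$
cover $X$, so it suffices to treat one of them.

Fix $M>\operatorname{diam}A$ and put $A_i=A\cap\Phi^{-1}(i)$. Then $\Psi_i$ is slicely constant on $A_i$. If $\Phi$ is constant on $A$, we are done. Otherwise, for $x\in A_i$ define
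$$\rho(x)=\sup\{f(x)-\sup f(A\setminus A_i):f\in F,\ \|f\|\le1\}.$$
Since $\Phi$ is slicely constant on $A$, we have $0<\rho(x)\le M$.

For each $x\in A_i$, choose $g_x\in F$ with $\|g_x\|\le1$ and a rational $\delta>0$ such that
$$y\in A_i,\quad g_x(y)>g_x(x)-\delta\quad\Longrightarrow\quad\Psi_i(y)=\Psi_i(x).\tag{1}$$
Then choose positive rationals $t,r$ with
$$tM<r<\rho(x)<r+t\delta/2.$$
Partition $A$ into countably many pieces according to the triple $(\delta,t,r)$. We show that $\Theta$ is slicely constant on each piece $A'$.

Let $x\in A'\cap A_i$. Choose $f\in F$ with $\|f\|\le1$ and $f(x)>s+r$, where $s=\sup f(A\setminus A_i)$. Put $h=f+tg_x$. Let $y\in A'$ satisfy $\Theta(y)\ne\Theta(x)$.

If $y\notin A_i$, then $f(y)\le s$, so $h(y)-h(x)<-r+tM$.

If $y\in A_i$, then
$$f(y)\le s+\rho(y)<s+r+t\delta/2<f(x)+t\delta/2.$$
Also $g_x(y)\le g_x(x)-\delta$ by (1). Hence $h(y)-h(x)<-t\delta/2$.

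Thus $\Theta$ is constant on $A'\cap\{h>h(x)-\eta\}$, where $\eta=\min\{r-tM,t\delta/2\}>0$. ∎

Taking $\Psi_i$ independent of $i$, we see that linear combinations of $\sigma$-slicely constant maps $X\to X$ are $\sigma$-slicely constant.

**Lemma 2.3** (cf. [18]). *Let $\mathcal F$ be a countable family of $\sigma$-slicely constant maps $X\to X$. Suppose that each $x\in X$ lies in the norm closure of $\{\Psi(x):\Psi\in\mathcal F\}$. Then $X$ admits an equivalent $\sigma(X,F)$-lsc LUR norm.*

*Proof.* Fix $\varepsilon>0$. For each $\Psi\in\mathcal F$, cover $X$ by countably many sets $A$ on which $\Psi$ is slicely constant. The countably many sets $\{x\in A:\|x-\Psi(x)\|<\varepsilon/3\}$ cover $X$. Any part of such a set on which $\Psi$ is constant has diameter at most $2\varepsilon/3$. Apply Theorem 2.1. ∎

## 3. Proof of Theorem A

Take $F=X^*$. For $x\ne0$, let $J(x)\in S_{X^*}$ be the derivative of the norm at $x$, so that $J(x)(x)=\|x\|$. For $r<\|x\|$, put
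$$S(x,r)=\{f\in B_{X^*}:f(x)>r\}.$$
This set contains $J(x)$. By Šmulyan's lemma [2, §I.1], its diameter tends to $0$ as $r\uparrow\|x\|$, and $J$ is norm-to-norm continuous on $X\setminus\{0\}$.

**Lemma 3.1.** *There is a $\sigma$-slicely constant map $\Phi:X\to X$ such that*
$$\|\Phi(x)\|=1\quad\text{and}\quad J(x)(\Phi(x))>\tfrac12\qquad(x\ne0).$$

*Proof.* Let $\bigcup_n\mathcal B_n$ be a $\sigma$-disjoint base for the norm topology of $X^*$, consisting of sets of diameter less than $1/4$. For each member $B$ that meets $S_{X^*}$, choose $v_B\in S_X$ on which some element of $B$ exceeds $3/4$. Then $f(v_B)>1/2$ for all $f\in B$.

For $x\ne0$, choose $n$ and $B_x\in\mathcal B_n$ with $J(x)\in B_x$. Then choose a rational $r<\|x\|$ with $S(x,r)\subset B_x$. Set $\Phi(x)=v_{B_x}$, and set $\Phi(0)=0$.

Let $A$ be the set of nonzero vectors for which a given pair $(n,r)$ was chosen. For $x\in A$, the half-space $H=\{y:J(x)(y)>r\}$ contains $x$. If $y\in A\cap H$, then
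$$J(x)\in S(y,r)\subset B_y.$$
So $B_x$ and $B_y$ meet. Both belong to $\mathcal B_n$, so they are equal, and $\Phi(y)=\Phi(x)$. ∎

Let $\mathcal F$ be the smallest family of maps $X\to X$ that contains the zero map and is closed under rational linear combinations and under the operation
$$\Psi\longmapsto\Psi',\qquad\Psi'(x)=\Phi\big(x-\Psi(x)\big).$$
This family is countable.

Every member of $\mathcal F$ is $\sigma$-slicely constant. Indeed, for each fixed $z\in X$ the map $x\mapsto\Phi(x-z)$ is $\sigma$-slicely constant. By Lemma 2.2, $\Psi'$ is therefore $\sigma$-slicely constant whenever $\Psi$ is.

Fix $x\in X$. The set $D=\{\Psi(x):\Psi\in\mathcal F\}$ is a vector space over $\mathbb Q$, so its closure $Y$ is a closed linear subspace of $X$. By Lemma 2.3, it remains to prove that $x\in Y$.

Suppose that $x\notin Y$. For $y\in D$, the unit vector $\Phi(x-y)$ belongs to $D$, so $\|J(x-y)|_Y\|>1/2$. By continuity of $J$,
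$$\|J(x-y)|_Y\|\ge\tfrac12\qquad\text{for all }y\in Y.\tag{2}$$

The function $y\mapsto\|x-y\|$ is continuous and bounded below on the Banach space $Y$. Ekeland's variational principle [3] gives $y_0\in Y$ with
$$\|x-y\|\ge\|x-y_0\|-\tfrac14\|y-y_0\|\qquad(y\in Y).$$
Taking directional derivatives at $y_0$ yields $\|J(x-y_0)|_Y\|\le1/4$. This contradicts (2), and Theorem A is proved. ∎

## 4. Proof of Theorem B

Let $K\in\mathcal W$ and $X=C(K)$. Let $F$ be the linear span of the point evaluations, so that $\sigma(X,F)=\tau_p$. Put $L=K^2\setminus\Delta$, a locally compact space. For $x\in C(K)$, define
$$\hat x(a,b)=x(a)-x(b).$$
For each $p\in L$, the functional $x\mapsto\hat x(p)$ belongs to $F$. For each $\varepsilon>0$, the set
$$Z_\varepsilon(x)=\{p\in L:\hat x(p)\ge\varepsilon\}$$
is compact.

A *layer* is a pair $(E,\mathcal V)$, where $E\subset L$ is closed and $\mathcal V$ is a disjoint family of nonempty relatively open subsets of $E$, each relatively compact in $L$. The restriction of a layer to a closed subset of $E$, with empty traces discarded, is again a layer.

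The next lemma is a version for $L$ of Haydon's [7, Lemma 3.3].

**Lemma 4.1.** *There is a countable set $\mathcal L$ of layers such that, for every nonempty compact $Z\subset L$, some $(E,\mathcal V)\in\mathcal L$ satisfies*
$$\emptyset\ne Z\cap E\subset\bigcup\mathcal V.$$

*Proof.* Let $\mathcal N_1,\mathcal N_2,\dots$ be isolated families of nonempty relatively compact sets that together cover $L$. Fix $n$. Put $S_n=\bigcup\mathcal N_n$ and let $E_n$ be its closure in $L$. For $N\in\mathcal N_n$, choose an open set $O_N$ with $O_N\cap S_n=N$, and put $V_N=O_N\cap E_n$.

Since $S_n$ is dense in $E_n$, the sets $V_N$ are pairwise disjoint and $V_N\subset\overline N$. So $(E_n,\mathcal V_n)$ is a layer, where $\mathcal V_n=\{V_N:N\in\mathcal N_n\}$. The set $E_n'=E_n\setminus\bigcup\mathcal V_n$ is closed and misses $S_n$.

Enumerate all the sets $E_n$ and $E'_n$ as $G_1,G_2,\dots$. Let $\mathcal L$ consist of the restrictions of the layers $(E_n,\mathcal V_n)$ to those finite intersections of the $G_j$ that are contained in $E_n$.

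Given $Z$, put $Z_0=Z$. Let $Z_j=Z_{j-1}\cap G_j$ if this set is nonempty, and say that $G_j$ is *used*. Otherwise let $Z_j=Z_{j-1}$. By compactness there is $p\in\bigcap_jZ_j$. Choose $n$ with $p\in S_n$.

Since $p\in E_n$, the set $E_n$ is used. Since $p\notin E'_n$, the set $E'_n$ is not used, so it misses $Z_j$ for large $j$. Thus for large $j$,
$$\emptyset\ne Z_j\subset E_n\setminus E'_n=\bigcup\mathcal V_n.$$
Restrict $(E_n,\mathcal V_n)$ to the intersection $E$ of the sets used up to such a stage $j$. Then $Z\cap E=Z_j$, as required. ∎

Fix $\varepsilon>0$ and write $Z(x)=Z_\varepsilon(x)$. The next lemma is a rigidity argument of a familiar kind; compare [7, Lemma 5.3].

**Lemma 4.2.** *Let $(E,\mathcal V)$ be a layer and let $A=\{x:Z(x)\cap E\subset\bigcup\mathcal V\}$. There is a $\sigma$-slicely constant map $\mathcal I$ on $A$ such that each $\mathcal I(x)$ is a finite subfamily of $\mathcal V$ covering $Z(x)\cap E$.*

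*Proof.* Put $s_V(x)=\sup_{p\in V}\hat x(p)$ and
$$\mathcal I(x)=\{V\in\mathcal V:s_V(x)\ge\varepsilon\}.$$
For $x\in A$, this family covers $Z(x)\cap E$.

As $\delta\downarrow0$, the compact sets $Z_{\varepsilon-\delta}(x)\cap E$ decrease to $Z(x)\cap E$. One of them is therefore contained in $\bigcup\mathcal V$, and so meets only finitely many members of $\mathcal V$. Hence $\mathcal I(x)$ is finite. Decreasing $\delta$ if necessary, we get a rational $\delta>0$ with
$$s_V(x)\le\varepsilon-\delta\qquad(V\in\mathcal V\setminus\mathcal I(x)).\tag{3}$$
Let $m=|\mathcal I(x)|$ and choose a rational $r$ with
$$r<\sum_{V\in\mathcal I(x)}s_V(x)<r+\delta.$$

Partition $A$ according to $(m,\delta,r)$. On a piece with $m=0$, the map $\mathcal I$ is constant. Let $x$ belong to a piece with $m\ge1$. Choose points $p_V\in V$, for $V\in\mathcal I(x)$, so that the functional
$$f(y)=\sum_{V\in\mathcal I(x)}\hat y(p_V)$$
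satisfies $f(x)>r$.

Suppose that $y$ lies in the same piece and $\mathcal I(y)\ne\mathcal I(x)$. The two families have the same size, so (3) applied to $y$ gives
$$f(y)\le\sum_{V\in\mathcal I(x)}s_V(y)\le\Big(\sum_{V\in\mathcal I(y)}s_V(y)\Big)-\delta<r.$$
Thus $\mathcal I$ is constant on the intersection of the piece with $\{f>r\}$. ∎

Let $\mathcal O$ be the family of relatively compact open subsets of $L$.

**Lemma 4.3.** *There are $\sigma$-slicely constant maps $U_k:C(K)\to\mathcal O$, $k\ge0$, such that every $x\in C(K)$ satisfies $Z(x)\subset U_k(x)$ for some $k$.*

*Proof.* For each relatively compact $V\subset L$, fix $V^*\in\mathcal O$ containing $V$. Let $(E_k,\mathcal V_k)_{k\ge0}$ now denote a list of the layers in $\mathcal L$ in which each occurs infinitely often.

For $k\ge0$ and $U\in\mathcal O$, define $\Gamma_{k,U}:C(K)\to\mathcal O$ as follows. Apply Lemma 4.2 to the restriction of $(E_k,\mathcal V_k)$ to $E_k\setminus U$, obtaining a set $A$ and a map $\mathcal I$. Put
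$$\Gamma_{k,U}(x)=\begin{cases}U\cup\bigcup\{V^*:V\in\mathcal I(x)\},&x\in A,\\ U,&x\notin A.\end{cases}$$
This map is $\sigma$-slicely constant. Define
$$U_0(x)=\emptyset,\qquad U_{k+1}(x)=\Gamma_{k,U_k(x)}(x).$$
By Lemma 2.2 and induction, every $U_k$ is $\sigma$-slicely constant.

Fix $x$. The compact sets $R_k=Z(x)\setminus U_k(x)$ decrease. Suppose that none is empty. Then $R=\bigcap_kR_k$ is nonempty, and Lemma 4.1 gives $(E,\mathcal V)\in\mathcal L$ with
$$\emptyset\ne R\cap E\subset\bigcup\mathcal V.$$
Since $E\setminus\bigcup\mathcal V$ is closed, compactness gives $R_k\cap E\subset\bigcup\mathcal V$ for all large $k$. Choose such a $k$ with $(E_k,\mathcal V_k)=(E,\mathcal V)$. Then the first case in the definition of $\Gamma_{k,U_k(x)}(x)$ applies, so $U_{k+1}(x)$ covers $R_k\cap E$. Hence $R_{k+1}\cap E=\emptyset$, contradicting $R\cap E\ne\emptyset$. ∎

We can now prove Theorem B. For each $U\in\mathcal O$, compactness of $\overline U$ gives a continuous map $\varphi_U$ from $K$ into some $\mathbb R^n$ with $\varphi_U(a)\ne\varphi_U(b)$ for all $(a,b)\in U$. The subspace
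$$Y_U=\{h\circ\varphi_U:h\in C(\varphi_U(K))\}$$
of $C(K)$ is separable. Fix a dense sequence $(y_{U,j})_j$ in it.

Suppose that $Z(x)\subset U$. Then $|x(a)-x(b)|<\varepsilon$ whenever $\varphi_U(a)=\varphi_U(b)$. For each $z\in\varphi_U(K)$, choose $a_z\in\varphi_U^{-1}(z)$. Since $\varphi_U$ is a closed map, $z$ has an open neighbourhood $W_z$ with $|x-x(a_z)|<\varepsilon$ on $\varphi_U^{-1}(W_z)$. Take a finite partition of unity $(h_z)$ on $\varphi_U(K)$ subordinate to these neighbourhoods. Then
$$\Big\|x-\sum_zx(a_z)\,h_z\circ\varphi_U\Big\|\le\varepsilon.$$
Consequently $\|x-y_{U,j}\|<2\varepsilon$ for some $j$.

By Lemma 4.3, the countably many maps $x\mapsto y_{U_k(x),j}$ are $\sigma$-slicely constant, and every $x$ lies within $2\varepsilon$ of its image under one of them. Collect these maps for $\varepsilon=1,\frac12,\frac13,\dots$ and apply Lemma 2.3. ∎

## 5. Proof of Theorem C

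### 5.1. Descriptive compacta

Let $\bigcup_n\mathcal N_n$ be a network for $K$, with each $\mathcal N_n$ isolated. For each $m,n$, the family
$$\{M\times N:M\in\mathcal N_m,\ N\in\mathcal N_n,\ \overline M\cap\overline N=\emptyset\}$$
is isolated and consists of relatively compact subsets of $K^2\setminus\Delta$. Distinct points of $K$ have disjoint closed neighbourhoods, so these families cover $K^2\setminus\Delta$. ∎

### 5.2. Separable Rosenthal compacta

Let $K$ be a pointwise compact set of Baire-one functions on a Polish space $P$, and let $D\subset K$ be countable and dense. Composing with a homeomorphism of $\mathbb R$ onto $(-1,1)$, we may assume that $K\subset[-1,1]^P$.

By Rosenthal's theorem [23], every sequence in $K$ has a pointwise convergent subsequence. The countably many functions in $D$ are Borel, so there is a finer Polish topology on $P$ that makes all of them continuous [11, §13]. We use this topology from now on. Fix a complete compatible metric and a countable base $\mathcal U$ of nonempty open sets, with $P\in\mathcal U$.

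For $t\in P$, define $e_t\in C(K)$ by $e_t(a)=a(t)$. For a nonempty finite indexed family $\mathbf U=(U_i)_{i\in I}$ of members of $\mathcal U$, put
$$A(\mathbf U)=\Big\{\frac1{|I|N}\sum_{i\in I}\sum_{j=1}^Ne_{t_{ij}}:\ N\ge1,\ t_{ij}\in U_i\Big\}.$$
Repetitions are allowed among both the sets and the points. The sets $A(\mathbf U)$ form a countable family $\mathcal A$ of subsets of the unit ball of $C(K)$.

The next lemma takes the place of Šmulyan's lemma. Its proof is in the spirit of the Rademacher trees of Riddle and Uhl [22].

**Lemma 5.1.** *Let $H\subset C(K)$ be a convex set containing some $e_t$. There is a decreasing sequence $(A_k)$ in $\mathcal A$ such that $A_k\cap H\ne\emptyset$ for all $k$ and $\operatorname{diam}(A_k\cap H)\to0$.*

*Proof.* We construct families $\mathbf U_k=(U_i)_{i\in I_k}$ and put $A_k=A(\mathbf U_k)$. Start with the one-member family $\mathbf U_0=(P)$.

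Suppose that $A_k\cap H$ is nonempty, and let $\delta_k$ be its diameter. Since $D$ is dense in $K$, there are $g_{1},g_{-1}\in A_k\cap H$ and $d_k\in D$ with
$$g_1(d_k)-g_{-1}(d_k)>\delta_k-2^{-k}.\tag{4}$$
By repeating points, write both functions with the same integer $N_k$:
$$g_s=\frac1{|I_k|N_k}\sum_{i\in I_k}\sum_{j=1}^{N_k}e_{t(i,j,s)},\qquad t(i,j,s)\in U_i,\quad s=\pm1.$$

Put $\Omega_k=\{1,\dots,N_k\}\times\{-1,1\}$ and $I_{k+1}=I_k\times\Omega_k$. For $i'=(i,j,s)\in I_{k+1}$, choose $U_{i'}\in\mathcal U$ containing $t(i')$ such that
$$\overline{U_{i'}}\subset U_i,\qquad\operatorname{diam}U_{i'}<2^{-k},\qquad\operatorname{osc}(d_k,U_{i'})<2^{-k}.$$
Each index in $I_k$ has the same number of successors, so $A_{k+1}\subset A_k$. Also $(g_1+g_{-1})/2\in A_{k+1}\cap H$. This completes the construction. The sequence $(\delta_k)$ is nonincreasing.

Give $\Omega=\prod_{k\ge0}\Omega_k$ the product $\mu$ of the uniform probability measures. Each $\omega\in\Omega$ determines a chain of indices $i_k(\omega)\in I_k$. By completeness, $\bigcap_kU_{i_k(\omega)}$ consists of a single point $T(\omega)$, and $T:\Omega\to P$ is continuous.

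Let $r_k(\omega)\in\{-1,1\}$ be the sign in the $k$th coordinate of $\omega$. The sequence $(r_k)$ is orthonormal in $L_2(\mu)$. By (4),
$$\int r_k(\omega)\,d_k\big(t(i_{k+1}(\omega))\big)\,d\mu(\omega)>\tfrac12(\delta_k-2^{-k}).$$
Both $T(\omega)$ and $t(i_{k+1}(\omega))$ lie in $U_{i_{k+1}(\omega)}$, where $d_k$ has oscillation less than $2^{-k}$. Hence
$$\int r_k\,(d_k\circ T)\,d\mu\ge\tfrac12\delta_k-2^{1-k}.\tag{5}$$

Some subsequence of $(d_k)$ converges pointwise on $P$. Along it, $d_k\circ T$ converges in $L_2(\mu)$ by bounded convergence. Since $r_k\to0$ weakly in $L_2(\mu)$, the left side of (5) tends to $0$ along this subsequence. As $(\delta_k)$ is nonincreasing, $\delta_k\to0$. ∎

We now build the cover of $L=K^2\setminus\Delta$. For $A\in\mathcal A$, a nonzero rational $q$, and $p\in L$, put
$$S(A,q,p)=\{g\in A:q\,\hat g(p)>1\}.$$
Let $\bigcup_n\mathcal B_n$ be a $\sigma$-disjoint base for the norm topology of $C(K)$. For each of the countably many triples $(A,q,n)$, consider the family of sets
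$$N_B=\{p\in L:\emptyset\ne S(A,q,p)\subset B\},\qquad B\in\mathcal B_n,\quad\operatorname{diam}B<\frac1{4|q|}.$$

*Each family is isolated.* The set
$$O_B=\{p\in L:q\,\hat g(p)>1\text{ for some }g\in A\cap B\}$$
is open and contains $N_B$. If it meets $N_{B'}$, then $B\cap B'\ne\emptyset$, so $B=B'$.

*Each $N_B$ is relatively compact.* Fix $g_B\in B$. For $p\in N_B$,
$$q\,\hat g_B(p)>1-2|q|\operatorname{diam}B>\tfrac12.$$
Thus $N_B$ lies in the compact set $Z_{1/2}(qg_B)$.

*The families cover $L$.* Let $p=(a,b)\in L$. Choose $t\in P$ and a rational $q$ with $q(a(t)-b(t))>1$. Apply Lemma 5.1 to $H=\{g:q\,\hat g(p)>1\}$. The nonempty sets $S(A_k,q,p)$ decrease and their diameters tend to $0$, so their closures have a common point $g\in C(K)$. Choose $n$ and $B\in\mathcal B_n$ with $g\in B$ and $\operatorname{diam}B<1/(4|q|)$. For large $k$ we have $S(A_k,q,p)\subset B$. So $p$ is covered by the family belonging to $(A_k,q,n)$.

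Hence $K\in\mathcal W$. ∎

### 5.3. Inverse systems with fully closed maps

Fix $\alpha<\gamma$ and write $\pi=\pi^{\alpha+1}_\alpha$. For $y\in K_\alpha$, put
$$R_y=\{(u,v):u,v\in\pi^{-1}(y),\ u\ne v\},\qquad R^\alpha=\bigcup_{y\in K_\alpha}R_y.$$

Each $R_y$ is relatively open in $R^\alpha$. To see this, let $(u,v)\in R_y$ and choose disjoint closed neighbourhoods $F_1,F_2$ of $u,v$ in $K_{\alpha+1}$. Since $\pi$ is fully closed, the set $Q=(\pi(F_1)\cap\pi(F_2))\setminus\{y\}$ is finite. Then
$$(F_1\setminus\pi^{-1}(Q))\times F_2$$
is a neighbourhood of $(u,v)$ whose intersection with $R^\alpha$ lies in $R_y$.

Since $\pi^{-1}(y)\in\mathcal W$, the set $R_y$ is covered by isolated families $\mathcal N_{y,n}$, $n\in\mathbb N$, of subsets of $R_y$ whose closures miss the diagonal. The sets $R_y$ are disjoint and open in $R^\alpha$, so each family $\mathcal N^\alpha_n=\bigcup_y\mathcal N_{y,n}$ is isolated.

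Take preimages of the members of $\mathcal N^\alpha_n$ under the continuous map $\pi^\gamma_{\alpha+1}\times\pi^\gamma_{\alpha+1}$. They form an isolated family of subsets of $K_\gamma^2$ whose closures miss the diagonal. As $\alpha$ and $n$ vary, we obtain countably many such families.

Finally, let $a\ne b$ in $K_\gamma$. The least ordinal at which their projections differ is not $0$, because $K_0$ is a point. It is not a limit ordinal, because the system is continuous. So it has the form $\alpha+1$, and the projection of $(a,b)$ to $K_{\alpha+1}^2$ belongs to $R^\alpha$. The families therefore cover $K_\gamma^2\setminus\Delta$. ∎

## 6. Proof of Corollary D

Every Banach space $E$ embeds isometrically in $C(B_{E^*},w^*)$. By Theorem B, $E$ is therefore LUR renormable whenever $(B_{E^*},w^*)\in\mathcal W$.

(1) Raja [21] proved that if $X^*$ has an equivalent weak\* LUR dual norm, then $(B_{X^*},w^*)$ is descriptive. Apply Theorem C(1).

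(2) Suppose that $X$ is separable and does not contain $\ell_1$. By the Odell–Rosenthal theorem [19], every element of $X^{**}$ is a Baire-one function on the compact metrizable space $(B_{X^*},w^*)$. Together with Goldstine's theorem, this shows that $(B_{X^{**}},w^*)$ is a separable Rosenthal compactum. It belongs to $\mathcal W$ by Theorem C(2).

If $E=X^*/M$ for a closed subspace $M$, then $(B_{E^*},w^*)$ is homeomorphic to the closed subset $B_{X^{**}}\cap M^\perp$. So it belongs to $\mathcal W$, and $E$ is LUR renormable.

Conversely, if $X$ contains $\ell_1$, then $\ell_\infty$ is isomorphic to a quotient of $X^*$. The space $\ell_\infty$ has no equivalent LUR norm ([12]; see [2, §II.7]). ∎

## References

1. G. R. Damai, P. M. Bajracharya, *Frechet differentiable norm and locally uniformly rotund renormings*, Appl. Appl. Math. 12 (2017), no. 1, Article 18.
2. R. Deville, G. Godefroy, V. Zizler, *Smoothness and Renormings in Banach Spaces*, Longman, 1993.
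3. I. Ekeland, *On the variational principle*, J. Math. Anal. Appl. 47 (1974), 324–353.
4. R. Engelking, *General Topology*, Heldermann, 1989.
5. S. P. Gul'ko, A. V. Ivanov, M. S. Shulikina, S. Troyanski, *Locally uniformly rotund renormings of the spaces of continuous functions on Fedorchuk compacts*, arXiv:1811.09200.
6. R. Haydon, *Trees in renorming theory*, Proc. London Math. Soc. 78 (1999), 541–584.
7. R. Haydon, *Locally uniformly convex norms in Banach spaces and their duals*, J. Funct. Anal. 254 (2008), 2023–2039; arXiv:math/0610420.
8. R. Haydon, J. E. Jayne, I. Namioka, C. A. Rogers, *Continuous functions on totally ordered spaces that are compact in their order topologies*, J. Funct. Anal. 178 (2000), 23–63.
9. R. Haydon, A. Moltó, J. Orihuela, *Spaces of functions with countably many discontinuities*, Israel J. Math. 158 (2007), 19–39; arXiv:math/0612307.
10. R. Haydon, C. A. Rogers, *A locally uniformly convex renorming for certain $C(K)$*, Mathematika 37 (1990), 1–8.
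11. A. S. Kechris, *Classical Descriptive Set Theory*, Springer, 1995.
12. J. Lindenstrauss, *Weakly compact sets: their topological properties and the Banach spaces they generate*, Ann. of Math. Studies 69 (1972), 235–273.
13. T. Manev, *Fully closed maps and LUR renormability*, arXiv:2312.03914.
14. T. Manev, *Continuous functions on limits of F-decomposable systems*, arXiv:2503.16626.
15. J. F. Martínez, A. Moltó, J. Orihuela, S. Troyanski, *On locally uniformly rotund renormings in $C(K)$ spaces*, Canad. J. Math. 62 (2010), 595–613.
16. J. Orihuela (joint work with V. Montesinos), *Separable faces and convex renormings of non-separable Banach spaces*, lecture abstract, Poznań, October 2024.
17. A. Moltó, J. Orihuela, S. Troyanski, *Locally uniformly rotund renorming and fragmentability*, Proc. London Math. Soc. 75 (1997), 619–640.
18. A. Moltó, J. Orihuela, S. Troyanski, M. Valdivia, *A Nonlinear Transfer Technique for Renorming*, Lecture Notes in Math. 1951, Springer, 2009.
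19. E. Odell, H. P. Rosenthal, *A double-dual characterization of separable Banach spaces containing $\ell^1$*, Israel J. Math. 20 (1975), 375–384.
20. M. Raja, *Locally uniformly rotund norms*, Mathematika 46 (1999), 343–358.
21. M. Raja, *Weak\* locally uniformly rotund norms and descriptive compacta*, J. Funct. Anal. 197 (2003), 1–13.
22. L. H. Riddle, J. J. Uhl, *Martingales and the fine line between Asplund spaces and spaces not containing a copy of $\ell_1$*, Lecture Notes in Math. 939, Springer, 1982, 145–156.
23. H. P. Rosenthal, *Point-wise compact subsets of the first Baire class*, Amer. J. Math. 99 (1977), 362–378.
24. S. Todorcevic, *Representing trees as relatively compact subsets of the first Baire class*, Bull. Cl. Sci. Math. Nat. Sci. Math. 30 (2005), 29–45.
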